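\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Sor}{S^{\mathrm{or}}}

\begin{document}
\title{Nonlinear Shrinkage of High-Dimensional Covariance Matrices Is Optimal Only for Normal Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A large covariance matrix with no known structure is usually estimated by keeping the sample eigenvectors and shrinking the sample eigenvalues. The benchmark for this approach is the Ledoit--P\'ech\'e oracle, whose limiting risk in the model $X=\Sigma^{1/2}Z$ does not depend on the distribution of the entries of $Z$. It is shown that the benchmark is optimal if and only if this distribution is normal. One polynomial-time estimator is constructed that requires no knowledge of the distribution or of the population eigenvectors. For every non-normal distribution with a finite fourth moment, and with dimension $p$ proportional to the sample size $N$, its limiting Frobenius risk is strictly below that of the oracle. The improvement is uniform over well-conditioned covariance matrices that are separated from the multiples of the identity. Near the identity and for regular densities, the same estimator attains the exact asymptotic minimax risk, also when $p$ is much larger than $N$. There, $N$ observations are worth $N(1+J)/2$ normal ones, where $J$ is the Fisher information of the entries. Finally, for entries such as standardized Poisson or binomial variables, a convex program recovers every positive definite covariance matrix exactly from $O(p)$ observations.
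\end{abstract}

\section{Introduction}
Suppose that a $p\times p$ covariance matrix $\Sigma$ is to be estimated from independent and identically distributed (i.i.d.) centered vectors $X_1,\ldots,X_N$, where $p$ is comparable to $N$ or larger. The sample covariance matrix
$$S=\frac1N\sum_{i=1}^N X_iX_i^T$$
is then inaccurate. If no sparsity or ordering of the variables can be assumed, the accepted remedy is to retain the eigenvectors of $S$ and correct its eigenvalues. Ledoit and Wolf (2004) did this linearly, by averaging $S$ with a multiple of the identity. Touloumis (2015) gave nonparametric estimators of the optimal weight for very large $p$, using the fact that the kurtosis has a negligible effect on that weight. Ledoit and P\'ech\'e (2011) found the limit of the best nonlinear correction, which is again the same for all distributions. Ledoit and Wolf (2012, 2020) turned it into feasible estimators.

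Since then, the best matrix with the sample eigenvectors, chosen with knowledge of $\Sigma$, has served as the benchmark. Lin and Pan (2024) and Ding, Li and Yang (2024) analyzed its approximation in detail, and Bodnar, Derumigny and Parolya (2026) developed higher-order shrinkage estimators. For normal data the benchmark is justified by a classical invariance argument; see Yekutieli et al.\ (2026) for a recent account. That argument does not apply to other distributions. Although the risk of the oracle is insensitive to non-normality, it does not follow that the smallest attainable risk is. We ask whether the sample eigenvectors can be improved when nothing is known about the population eigenvectors.

We show that they can be improved exactly when the data are not normal, and we measure the improvement in two settings.
\begin{enumerate}
\item[(i)] For every non-normal distribution with four moments, one estimator beats the oracle at all well-conditioned covariance matrices that are separated from the multiples of the identity (Theorem~\ref{main}).
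\item[(ii)] Near the identity this estimator is exactly asymptotically minimax, and it multiplies the effective sample size by $(1+J)/2$ (Theorem~\ref{pinsker}).
\item[(iii)] For distributions with an atom at an endpoint of the support, an arbitrary $\Sigma$ can be recovered without error from $O(p)$ observations (Theorem~\ref{exact}).
\end{enumerate}

The closest earlier results concern perturbations of finite rank. Perry et al.\ (2018) showed that an entrywise transformation improves principal component analysis under non-normal noise, with a gain governed by Fisher information. Jung, Chung and Lee (2021) obtained such an improvement in the model considered here when $\Sigma-I_p$ has rank one. In fixed dimension, efficient use of an unknown source distribution is well understood in independent component analysis (Chen and Bickel, 2006). These results do not cover an unstructured matrix with of order $p^2$ unknown entries and $N$ of order $p$. We know of no earlier estimator that uniformly improves on the oracle in that setting.

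Section~\ref{frame} describes the model and the benchmark. Section~\ref{results} constructs the estimator and states the theorems. Section~\ref{examples} evaluates them for standard distributions, and Section~\ref{disc} discusses their scope. The proofs are in the appendix. For $p\times p$ matrices we write $\tau(M)=\tr(M)/p$, $\|M\|_F^2=\tau(M^*M)$ for the scaled Frobenius norm, $\langle\cdot,\cdot\rangle$ for its inner product, and $\|M\|$ for the operator norm. Further, $D_M$ is the diagonal part of $M$ and $[M,M']=MM'-M'M$. The Euclidean norm of a vector is $|v|$, and $\ii=\sqrt{-1}$.

\section{Framework and Benchmark}\label{frame}
We work with the model
\begin{equation}\label{model}
X_i=AZ_i,\qquad A=\Sigma^{1/2},\qquad i=1,\ldots,N,
\end{equation}
where $A$ is the symmetric positive definite square root of $\Sigma$. The entries $Z_{ia}$ are i.i.d.\ copies of a variable $Z$ with $\E[Z]=0$, $\E[Z^2]=1$ and $\E[Z^4]<\infty$. The distribution of $Z$ is fixed and unknown. This is the model of Ledoit and P\'ech\'e (2011) and of Ledoit and Wolf (2012), and it is the centered i.i.d.\ case of the model of Touloumis (2015). The risk of an estimator $\tilde S$ is $R(\tilde S,\Sigma)=\E\|\tilde S-\Sigma\|_F^2$.

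Let $P_\ell$ be the projection onto the eigenspace of $S$ with eigenvalue $\ell$. The oracle is
$$\Sor=\sum_{\ell}\frac{\tr(P_\ell\Sigma)}{\tr(P_\ell)}\,P_\ell ,$$
the orthogonal projection of $\Sigma$ onto the functions of $S$. In every sample, its loss is at most that of any rotation-equivariant estimator based on $S$. The same is true for any combination of $S$ and $I_p$, however the weights are chosen.

For $L>1$ and $0\le\delta<(L-1/L)/2$, we consider the class
$$\mathcal C(L,\delta)=\{\Sigma:\ L^{-1}I_p\preceq\Sigma\preceq LI_p,\ \ \|\Sigma-\tau(\Sigma)I_p\|_F\ge\delta\}.$$
It places no restriction on the eigenvectors. A strict improvement requires $\delta>0$, because the oracle has zero loss when $\Sigma$ is a multiple of $I_p$.

\section{Main Results}\label{results}
The construction rests on three observations, which we first describe informally.

First, every commutator $[S,M]$ is orthogonal to all functions of $S$. If it has a positive inner product with $\Sigma$, adding a small multiple of it improves every eigenvalue shrinkage estimator.

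Second, suppose that the $Z_i$ were observed, and let $M=N^{-1}\sum_i(Z_iX_i^T-X_iZ_i^T)$. Then $\langle[S,M],\Sigma\rangle$ would be close to $2p/N$ times
\begin{equation}\label{positive}
\tau(\Sigma^2)\tau(A)-\tau(\Sigma)\tau(\Sigma A)
=\frac1{2p^2}\sum_{j,k}\frac{a_ja_k}{a_j+a_k}(a_j^2-a_k^2)^2\ \ge\ \frac{\delta^2}{2\sqrt L},
\end{equation}
where the $a_j$ are the eigenvalues of $A$ and $\Sigma\in\mathcal C(L,\delta)$.

Third, $Z_i$ can be replaced by a noisy surrogate $Y_i$, provided that $\E[Y_iZ_i^T]$ is close to $I_p$. We obtain such a surrogate from the failure of Stein's identity $\E[Z\psi(Z)]=\E[\psi'(Z)]$, which holds for all smooth $\psi$ only under normality.

We now define the estimator. Put $m=\lceil\log N\rceil$ and $n=\lfloor N(1-1/m)/2\rfloor$. Split the observations into parts $\mathcal I_1$ and $\mathcal I_2$ of size $n$, and a remainder $\mathcal I_3$ of size at least $N/m$. Let $S_1,S_2,S_3$ be their sample covariance matrices, and let $S_0=(S_1+S_2)/2$.

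Given a polynomial $q(t)=\sum_{l=0}^kq_lt^l$, take $k$ disjoint blocks of size $\lfloor n/k\rfloor$ from $\mathcal I_1$, with sample covariance matrices $S_{(1)},\ldots,S_{(k)}$. No blocks are needed if $k=0$. The matrix
$$Q=q_0I_p+\sum_{l=1}^kq_l\,S_{(1)}\cdots S_{(l)}$$
is unbiased for $q(\Sigma)$. For $\kappa>0$ let $\mathrm{inv}_\kappa(z)=\bar z/\max\{|z|^2,\kappa^2\}$, which equals $1/z$ when $|z|\ge\kappa$. For $i\in\mathcal I_2$ define
\begin{equation}\label{surrogate}
V_i=QX_i,\qquad \hat\varphi_a=\frac1n\sum_{j\in\mathcal I_2}e^{\ii V_{ja}},\qquad
Y_{ia}=\mathrm{inv}_\kappa(\hat\varphi_a)\,e^{\ii V_{ia}}-\ii V_{ia},
\end{equation}
and form the complex symmetric matrix
$$T(q,\kappa)=[S_0,\hat\Gamma-\hat\Gamma^T],\qquad \hat\Gamma=\frac1n\sum_{i\in\mathcal I_2}Y_iX_i^T .$$

Fix an enumeration $(q^{(j)},\kappa_j,\omega_j)_{j\ge1}$ of all triples consisting of a polynomial with rational coefficients, a positive rational and a rational. Choose it so that the $j$-th triple has degree at most $j$ and description length $O(j)$. We use the following target matrices:
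\begin{enumerate}
\item[(a)] $I_p,S_0,S_0^2,\ldots,S_0^m$ and $D_{S_0}$;
\item[(b)] the real and imaginary parts of $T(q^{(j)},\kappa_j)$, for $j\le m$;
\item[(c)] $U_\psi-D_{U_\psi}$ for $\psi(x)=\cos(\omega_jx)$ and $\psi(x)=\sin(\omega_jx)$, $j\le m$, where $\psi$ acts entrywise and
$$U_\psi=\frac1{2n}\sum_{i\in\mathcal I_1\cup\mathcal I_2}\{\psi(X_i)X_i^T+X_i\psi(X_i)^T\}.$$
\end{enumerate}
Let $\mathcal T$ be their real linear span, whose dimension is at most $5m+2$. The proposed estimator is the least squares fit
$$\hat S=\mathop{\mathrm{argmin}}_{M\in\mathcal T}\|M-S_3\|_F .$$
It does not depend on $L$, $\delta$ or the distribution of $Z$.

\begin{theorem}\label{main}
Assume model~\eqref{model} and $p/N\to c\in(0,\infty)$. Fix $L>1$ and $0<\delta<(L-1/L)/2$.
\begin{enumerate}
\item[(i)] For every distribution of $Z$,
$$\limsup_{N\to\infty}\ \sup_{\Sigma\in\mathcal C(L,0)}\{R(\hat S,\Sigma)-R(\Sor,\Sigma)\}\le0 .$$
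\item[(ii)] If $Z$ is not normal, then
$$\limsup_{N\to\infty}\ \sup_{\Sigma\in\mathcal C(L,\delta)}\{R(\hat S,\Sigma)-R(\Sor,\Sigma)\}<0 .$$
\item[(iii)] If $Z$ is normal and $\mathcal C(L,\delta)$ is nonempty, then every estimator $\tilde S$ satisfies
$$\sup_{\Sigma\in\mathcal C(L,\delta)}\{R(\tilde S,\Sigma)-R(\Sor,\Sigma)\}\ge0 .$$
\end{enumerate}
\end{theorem}

Part (ii) is the main result. It holds for every $c$, including $c>1$, and it covers distributions whose first four moments are those of the normal. Part (i) is the usual guarantee for nonlinear shrinkage, and part (iii) is the classical invariance bound.

\subsection{Exact minimax risk near the target matrix}
Shrinkage is most effective when $\Sigma$ is close to the target. In that case we can find the largest possible improvement. Let
$$\mathcal N(\delta)=\{\Sigma:\ \|\Sigma-I_p\|_F\le\delta,\ \ \|\Sigma-I_p\|\le3\delta\}.$$
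If $\|\Sigma-I_p\|_F=\delta$, the best fixed convex combination of $S$ and $I_p$ has risk $R$ given by $1/R=1/\delta^2+1/R(S,\Sigma)$. On $\mathcal N(\delta)$ we have $R(S,\Sigma)\sim p/N$ as $\delta\to0$ and $p\to\infty$. We therefore define the effective sample size of an estimator by
$$\sup_{\Sigma\in\mathcal N(\delta)}R(\tilde S,\Sigma)=\left(\frac1{\delta^2}+\frac{N_{\mathrm{eff}}(\tilde S)}p\right)^{-1},$$
so that this linear shrinkage rule has $N_{\mathrm{eff}}\sim N$. The leading term of $N_{\mathrm{eff}}$ determines the leading terms of both the maximum risk and its difference from $\delta^2$. It thus remains informative when $p$ is far larger than $N$.

The Fisher information of $Z$ is $J=\sup_\psi(\E[\psi'(Z)])^2/\E[\psi^2(Z)]$, taken over continuously differentiable $\psi$ with compact support and $\E[\psi^2(Z)]>0$. It is finite exactly when $Z$ has an absolutely continuous density $f$ whose score $\rho=-f'/f$ has a finite second moment, and then $J=\E[\rho^2(Z)]$ (Huber and Ronchetti, 2009, Theorem 4.2). One has $J\ge1$, with equality only for normal $Z$.

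\begin{theorem}\label{pinsker}
Assume model~\eqref{model}. Let $N\to\infty$ with $\delta\to0$, $N\delta^2/\log N\to\infty$ and $N\delta^2=O(p)$.
\begin{enumerate}
\item[(i)] For every distribution of $Z$, including those with $J=\infty$,
$$\liminf N_{\mathrm{eff}}(\hat S)/N\ge(1+J)/2 .$$
\item[(ii)] If $J<\infty$ and $\E[Z^2\rho^2(Z)]<\infty$, then every estimator $\tilde S$, even one that knows $f$ and $\delta$, satisfies
$$\limsup N_{\mathrm{eff}}(\tilde S)/N\le(1+J)/2 .$$
\end{enumerate}
\end{theorem}

There is no upper bound on $p$, and the condition $N\delta^2=O(p)$ is automatic when $N=O(p)$. Since $\delta$ may tend to zero arbitrarily slowly, we also obtain a quantitative comparison with the oracle.

\begin{corollary}\label{cor}
Let $p/N\to c\in(0,\infty)$ and let $Z$ be as in Theorem~\ref{pinsker}(ii). If first $N\to\infty$, with either the upper or the lower limit, and then $\delta\to0$,
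$$\frac{\delta^2-\sup_{\mathcal N(\delta)}R(\hat S,\Sigma)}{\delta^4}\to\frac{1+J}{2c},\qquad
\frac{\delta^2-\sup_{\mathcal N(\delta)}R(\Sor,\Sigma)}{\delta^4}\to\frac1c .$$
\end{corollary}

Hence the oracle achieves only a fraction $2/(1+J)$ of the attainable improvement over the target.

\subsection{Exact recovery}
For some discrete distributions the estimation error can be removed altogether. Suppose that $z_-\le Z\le z_+$, where $-\infty\le z_-<0<z_+\le\infty$. Consider the following convex program over symmetric positive definite matrices $W$:
\begin{equation}\label{program}
\text{maximize }\log\det W\quad\text{subject to}\quad z_-\le(WX_i)_a\le z_+\ \text{ for all } i,a .
\end{equation}

\begin{theorem}\label{exact}
Assume model~\eqref{model} and $\pi_0=\mathrm P(Z\in\{z_-,z_+\})>0$. There is a constant $C$, depending only on the distribution of $Z$, such that the following holds for $p\ge2$ and $N\ge Cp$. With probability at least $1-Ce^{-p/C}$, simultaneously for all positive definite $\Sigma$, the unique solution of~\eqref{program} is $\Sigma^{-1/2}$.

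If $Z$ is symmetric and $z_-=-z_+$, then $N\ge(2+\varepsilon)p/\pi_0$ suffices for any $\varepsilon>0$, with $C$ in the probability bound depending also on $\varepsilon$.
\end{theorem}

For random signs, $(2+\varepsilon)p$ observations are enough. For comparison, when $N<p$ even the pairs $(X_i,Z_i)$ do not determine $\Sigma$: the matrix $A+vv^T$ produces the same data whenever $v$ is orthogonal to all the $Z_i$. In the symmetric and the one-sided cases the endpoint need not be known. Replacing its absolute value by one only rescales the solution, so $\Sigma$ is recovered up to a scalar, which can be estimated from $\tr(S)$.

\subsection{Remarks}
The improvement is not confined to model~\eqref{model}. It also occurs in a factor model that involves no choice of square root, with any number of factors.

\begin{proposition}\label{factor}
Fix $0<\sigma\le L^{-1/2}$. Let $X_i=F_i+\sigma Z_i$, where the $F_i$ are i.i.d.\ $\mathrm N_p(0,\Sigma-\sigma^2I_p)$ and independent of the $Z_i$. Then Theorem~\ref{main} holds with the same estimator $\hat S$.
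\end{proposition}

Several ingredients have earlier sources. Shrinkage towards several targets was studied by Lancewicki and Aladjem (2014), and sample splitting for eigenvalue shrinkage by Lam (2016). Derivatives of the log characteristic function were used for source separation by Yeredor (2000). Theorem~\ref{pinsker} is a result of the type introduced by Pinsker (1980), and its lower bound uses the van Trees inequality as in Gill and Levit (1995). Determinant maximization under box constraints was proposed for blind decoding by Dean, Wootters and Goldsmith (2019). Their mixing matrix is unrestricted and their program is not convex.

\subsection{Implementation}
Computing $\hat S$ requires $O(\log^2N)$ matrix products, $O(Np\log N)$ evaluations of trigonometric functions, and a least squares fit with $O(\log N)$ coefficients. The estimator is equivariant under permutations of the variables. It can be made positive definite by raising any eigenvalue below $1/N$ to $1/N$. This is a projection onto a convex set that contains $\Sigma$ for large $N$, so Theorems~\ref{main} and~\ref{pinsker} are unaffected.

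\section{Examples}\label{examples}
Table~\ref{tab} evaluates Theorem~\ref{pinsker} for several distributions, each standardized to mean zero and variance one. The entries are exact limits and do not come from simulation.

\begin{table}[h]
\centering
\caption{Limiting effective sample size of $\hat S$ near the identity.}\label{tab}
\begin{tabular}{lcc}
\toprule
Distribution of $Z$ & $J$ & $N_{\mathrm{eff}}/N$\\
\midrule
Normal & $1$ & $1$\\
Student $t$ with 5 degrees of freedom & $5/4$ & $9/8$\\
Laplace & $2$ & $3/2$\\
Gamma with shape $k>2$ & $k/(k-2)$ & $(k-1)/(k-2)$\\
Exponential, uniform, or any discrete distribution & $\infty$ & $\infty$\\
\bottomrule
\end{tabular}
\end{table}

Touloumis (2015) used gamma entries with shape 4 to check that linear shrinkage performs as it does for normal data. For those entries, and near the identity, linear shrinkage needs $50\%$ more observations to match $\hat S$. Standardized Poisson, binomial and negative binomial variables have an atom at their lower endpoint, so Theorem~\ref{exact} applies to them.

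\section{Discussion}\label{disc}
In the standard nonparametric model, keeping the sample eigenvectors is optimal only under normality. For any other distribution with four moments, the data contain information about the population eigenvectors that eigenvalue shrinkage discards, and some of it can be extracted in polynomial time.

The results use the structure of the model and not only its second moments. We make no claim when the $Z_{ia}$ are merely uncorrelated, or when $A$ is an arbitrary matrix with $AA^T=\Sigma$. The mean is assumed known. The list of targets is designed to cover all distributions at once, and the gap proved in Theorem~\ref{main}(ii) can be very small. We have not studied finite-sample performance. The main open problem is to find the exact minimax risk when both $c$ and $\delta$ are fixed.

\appendix
\section{Useful Results}\label{useful}
The letter $C$ denotes constants that do not depend on $N$, $p$ or the particular $\Sigma$. ``With high probability'' means with probability tending to one. The following standard facts hold when $\Sigma\in\mathcal C(L,0)$.
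\begin{enumerate}
\item[(A1)] For any complex matrix $M$, $\Var[X_1^TMX_1]\le C\,\tr(M^*M)$. In particular, $\E[(v^TX_1)^4]\le C|v|^4$ and $\E|X_1|^4\le Cp^2$.
\item[(A2)] If $p/N\to c\in(0,\infty)$, then $\|S\|\le C$ with high probability, where $C$ depends only on $L$ and $c$ (Yin, Bai and Krishnaiah, 1988).
\item[(A3)] Suppose also that the spectral distribution of $\Sigma$ converges to $H$. Then that of $S$ converges weakly, in probability, to a compactly supported distribution $F$ determined by $(H,c)$ (Silverstein, 1995; Bai and Zhou, 2008). One has $F(\{0\})=(1-1/c)_+$, and the Stieltjes transform of $F$ extends continuously from the upper half-plane to $(0,\infty)$ (Silverstein and Choi, 1995).
\end{enumerate}
These facts also hold in the model of Proposition~\ref{factor}. There $X_i$ is a bounded linear image of $2p$ independent standardized variables with bounded fourth moments, which gives (A1). The triangle inequality for the data matrices gives (A2), and (A1) implies the quadratic form condition of Bai and Zhou. Lemmas~\ref{holdout}--\ref{comm} use only (A1)--(A3).

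\begin{lemma}\label{holdout}
$R(\hat S,\Sigma)\le\E\big[\min_{M\in\mathcal T}\|M-\Sigma\|_F^2\big]+Cm^2/(pN)$.
\end{lemma}

\begin{proof}
Condition on $\mathcal I_1\cup\mathcal I_2$, and let $(E_k)$ be an orthonormal basis of $\mathcal T$. Then
$$\|\hat S-\Sigma\|_F^2=\min_{M\in\mathcal T}\|M-\Sigma\|_F^2+\sum_k\langle E_k,S_3-\Sigma\rangle^2 .$$
Since $\tr(E_k^2)=p$, (A1) bounds the expectation of each summand by $C/(p|\mathcal I_3|)\le Cm/(pN)$. There are at most $5m+2$ summands.
\end{proof}

The next lemma is in substance known; compare Ledoit and P\'ech\'e (2011), Lolas (2020) and Lin and Pan (2024). We prove it because we need it under four moments, for all $c$ and without regularity of $H$.

\begin{lemma}\label{oracle}
In the setting of (A3), $\|\Sor-\Sigma\|_F^2$ converges in probability to a number $R_{H,c}$ that depends only on $(H,c)$. For each $\varepsilon>0$ there is a polynomial $h$, depending only on $(H,c,\varepsilon)$, such that $\|h(S)-\Sigma\|_F^2\le R_{H,c}+\varepsilon$ with high probability.
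\end{lemma}

\begin{proof}
Let $(\ell_j,u_j)$ be the eigenvalues and orthonormal eigenvectors of $S$. Let $F_N$ put mass $1/p$ at each $\ell_j$, let $\Psi_N$ put mass $u_j^T\Sigma u_j/p$ at $\ell_j$, and let $\Omega_N$ put mass $(u_j^T\Sigma u_k)^2/p$ at $(\ell_j,\ell_k)$. Then $\Psi_N\le LF_N$, and the marginals of $\Omega_N$ are at most $L^2F_N$.

For non-real $z$, put $G_z=(S-zI_p)^{-1}$ and $s_z=1+\tr(\Sigma G_z)/N$. Let $G_z^{(i)}$ be the resolvent of $S-X_iX_i^T/N$. The Sherman--Morrison formula gives
$$G_zX_i=\frac{G_z^{(i)}X_i}{1+X_i^TG_z^{(i)}X_i/N}.$$
Both this denominator and $s_z$ have modulus at least $|\mathrm{Im}\,z|/|z|$. By (A1), the quadratic forms in $X_i$ may be replaced by traces. Restoring the $i$-th observation changes those traces by $O(1)$. Summing over $i$, we obtain for $M\in\{I_p,\Sigma\}$
\begin{equation}\label{loo}
s_z\,\tau(SG_z)=\tau(\Sigma G_z)+o_P(1),\qquad
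s_zs_{z'}\,\tau(SG_zMG_{z'})=\tau(\Sigma G_zMG_{z'})+o_P(1).
\end{equation}

Let $t(z)=1-c\int\ell(\ell-z)^{-1}dF(\ell)$. The first identity gives $t(z)s_z\to1$ in probability, which determines the limit of the Stieltjes transform of $\Psi_N$. The second, with $M=\Sigma$, then determines the limit of the two-variable transform of $\Omega_N$. Hence $\Psi_N$ and $\Omega_N$ converge weakly, in probability, to measures $\Psi$ and $\Omega$ that depend only on $(H,c)$. Write $d\Psi=\xi\,dF$ with $0\le\xi\le L$. Taking $z'=\bar z$ in~\eqref{loo} yields
$$\int\frac{\ell\,dF}{|\ell-z|^2}=|t(z)|^2\int\frac{d\Psi}{|\ell-z|^2},\qquad
\int\frac{\ell\,d\Psi}{|\ell-z|^2}=|t(z)|^2\iint\frac{d\Omega(\ell,\ell')}{(\ell-z)(\ell'-\bar z)} .$$
Set $z=x+\ii\eta$. Multiply by $\eta/\pi$ and by a continuous function of $x$ with compact support in $(0,\infty)$, integrate over $x$, and let $\eta\downarrow0$. The integral of $(\eta/\pi)|\ell-z|^{-1}|\ell'-z|^{-1}$ is at most one, and it tends to zero if $\ell\ne\ell'$. For $\ell=\ell'$ the integrand is the Poisson kernel. By (A3) and dominated convergence,
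$$\ell\,dF=|t(\ell)|^2d\Psi,\qquad \ell\,d\Psi=|t(\ell)|^2d\Omega_{\mathrm{diag}}\qquad\text{on }(0,\infty),$$
where $\Omega_{\mathrm{diag}}$ is the restriction of $\Omega$ to the diagonal. Since $\Omega_{\mathrm{diag}}\le L^2F$, it follows that $d\Omega_{\mathrm{diag}}=\xi^2dF$ on $(0,\infty)$.

Define $R_{H,c}=\int x^2dH-\int\xi^2dF$. For a polynomial $h$, (A2) and the weak limits give
$$\|h(S)-\Sigma\|_F^2\to R_{H,c}+\int(h-\xi)^2dF$$
in probability. Polynomials are dense in $L^2(F)$. This proves the second claim and the upper bound in the first.

For the lower bound, note that $\|\Sor-\Sigma\|_F^2=\tau(\Sigma^2)-\|\Sor\|_F^2$. Work along a subsequence on which the weak limits hold almost surely, and fix $\eta>0$. We split $\|\Sor\|_F^2$ into three parts.
\begin{itemize}
\item Since $\tr^2(P_\ell\Sigma)/\tr(P_\ell)\le\tr(P_\ell\Sigma P_\ell\Sigma)$, the eigenvalues $\ell\ge\eta$ contribute at most $\Omega_N(\{\ell=\ell'\ge\eta\})$. This set is closed, so the upper limit is at most $\int_{[\eta,\infty)}\xi^2dF$.
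\item The eigenvalues in $(0,\eta)$ contribute at most $L^2F_N((0,\eta))$. Because $F_N(\{0\})\ge(1-N/p)_+$, the upper limit is at most $L^2F((0,\eta])$, which vanishes as $\eta\downarrow0$.
\item The last bound also shows that $F_N(\{0\})\to F(\{0\})$ and $\Psi_N(\{0\})\to\Psi(\{0\})$. The null space contributes $\Psi_N(\{0\})^2/F_N(\{0\})\le L^2F_N(\{0\})$, which therefore tends to $\int_{\{0\}}\xi^2dF$.
\end{itemize}
Thus $\limsup\|\Sor\|_F^2\le\int\xi^2dF$.
\end{proof}

\section{Proofs of Theorem~\ref{main} and Proposition~\ref{factor}}
In this section $p/N\to c$, so that $p/n\to2c$, and $\Sigma$ runs through an arbitrary sequence in $\mathcal C(L,0)$. We write $\E_1$ for expectation given the observations in $\mathcal I_1$.

\begin{lemma}\label{comm}
For $i\in\mathcal I_2$ let $y_i=\Phi(X_i)\in\mathbb R^p$, where the map $\Phi$ may depend on $\mathcal I_1$. Suppose that $\E_1|y_i|^4\le Cp^2$ with high probability. Put $\Gamma=\E_1[y_iX_i^T]$, $\Gamma_n=n^{-1}\sum_{i\in\mathcal I_2}y_iX_i^T$ and $T=[S_0,\Gamma_n-\Gamma_n^T]$. Then $\|T\|_F\le C$ with high probability, and
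$$\langle T,\Sigma\rangle=\frac pn\{\tau(\Sigma^2)\tau(\Gamma)-\tau(\Sigma)\tau(\Sigma\Gamma)\}+\tau(\Gamma[\Sigma,S_1])+o_P(1).$$
\end{lemma}

\begin{proof}
Condition on $\mathcal I_1$, on the event that the moment bound holds and $\|S_1\|\le C$. Then $\E_1[|X_i|^2|y_i|^2]\le Cp^2$. For arbitrary vectors $y_i$, real or complex,
\begin{equation}\label{cross}
\Big\|\frac1n\sum_{i\in\mathcal I_2}y_iX_i^T\Big\|_F^2\le\frac{\|S_2\|}{pn}\sum_{i\in\mathcal I_2}|y_i|^2 .
\end{equation}
Together with (A2), Chebyshev's inequality and $\|T\|_F\le4\|S_0\|\|\Gamma_n\|_F$, this bounds $\|T\|_F$.

As $[\Sigma,S_0]$ is antisymmetric,
$$\langle T,\Sigma\rangle=2\tau(\Gamma_n[\Sigma,S_0])=\tau(\Gamma_n[\Sigma,S_1])+\tau(\Gamma_n[\Sigma,S_2]).$$
The first term has conditional mean $\tau(\Gamma[\Sigma,S_1])$ and conditional variance at most $C/n$. The second equals $(pn^2)^{-1}\sum_{i,j\in\mathcal I_2}h_{ij}$, where
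$$h_{ij}=X_i^T[\Sigma,X_jX_j^T]\,y_i=(X_i^T\Sigma X_j)(X_j^Ty_i)-(X_i^TX_j)(X_j^T\Sigma y_i).$$

Given also $X_i$, the $h_{ij}$ with $j\ne i$ are independent. They have mean zero because $[\Sigma,\Sigma]=0$, and second moment at most $C|X_i|^2|y_i|^2$ by (A1). Hence $\E_1|\sum_{j\ne i}h_{ij}|\le Cp\sqrt n$ for each $i$, and the terms with $j\neq i$ contribute $O_P(n^{-1/2})$.

In $h_{ii}$, replace $X_i^T\Sigma X_i$ by $\tr(\Sigma^2)$ and $X_i^TX_i$ by $\tr(\Sigma)$. By (A1) and the Cauchy--Schwarz inequality, the expected absolute error is $O(p^{3/2})$ for each $i$. Its total contribution is $O_P(\sqrt p/n)$. Finally, the averages of $X_i^Ty_i/p$ and $X_i^T\Sigma y_i/p$ have means $\tau(\Gamma)$ and $\tau(\Sigma\Gamma)$, and variances at most $C/n$.
\end{proof}

Let $Y_i^\circ$ be defined as $Y_i$ in~\eqref{surrogate}, with $\varphi_a=\E_1[e^{\ii V_{ia}}]$ in place of $\hat\varphi_a$. The function $\mathrm{inv}_\kappa$ is bounded by $1/\kappa$ and has Lipschitz constant $1/\kappa^2$. Since $\E_1|\hat\varphi_a-\varphi_a|^2\le1/n$, we have $\E_1|Y_i-Y_i^\circ|^2\le p/(n\kappa^4)$. By~\eqref{cross} and (A2), for fixed $q$ and $\kappa$,
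\begin{equation}\label{replace}
\text{replacing $Y_i$ by $Y_i^\circ$ changes $T(q,\kappa)$ by $o_P(1)$ in $\|\cdot\|_F$.}
\end{equation}

\begin{lemma}\label{latent}
Assume model~\eqref{model} with $Z$ not normal, and let $\varepsilon>0$. There are a rational polynomial $q$, a rational $\kappa>0$ and $\zeta\in\mathbb C$ such that $y_i=\mathrm{Re}(\zeta Y_i^\circ)$ satisfies, with high probability,
$$\E_1|y_i|^4\le Cp^2\qquad\text{and}\qquad\|\E_1[y_iX_i^T]-A\|_F\le\varepsilon .$$
Here $q,\kappa,\zeta$ and $C$ depend only on $\varepsilon$, $L$, $c$ and the distribution of $Z$.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of the constants.} The characteristic function $\varphi$ of $Z$ satisfies $|\varphi(u)|\ge1-u^2/2\ge e^{-u^2}$ on $[-1,1]$. On this interval let
$$g(u)=\frac{\varphi'(u)}{\varphi(u)}+u .$$
The function $g$ is twice continuously differentiable and $g(0)=g'(0)=0$. So it is Lipschitz, and $|g(u)|\le Cu^2$. If $g$ vanished on $(0,1/2)$, then $\varphi(u)=e^{-u^2/2}$ near zero. In that case $Z$ would have all the moments of the standard normal distribution, and would be normal. We can therefore fix $\omega\in(0,1/2)$ with $g(\omega)\ne0$, and we put $\zeta=\ii/g(\omega)$.

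Let $\eta\in(0,1/4)$, to be chosen at the end. Take a rational polynomial $q$ with $|q(t)\sqrt t-\omega|\le\eta$ on $[1/L,L]$. Put $M=QA$, so that $V_i=MZ_i$. Then $\E[M]=q(\Sigma)A$ and $\|\E[M]-\omega I_p\|\le\eta$. By (A2), $\|M\|\le C_q$ with high probability, for a constant $C_q$. Choose a rational $\kappa\in(0,e^{-C_q^2})$. On the event $\|M\|\le C_q$ we have $\E_1[y_{ia}^4]\le C$ for every $a$, which gives the first assertion.

\emph{Step 2: most rows of $M$ are close to their means in the $\ell^4$ norm.} Call row $a$ good if $\sum_b(M_{ab}-\E[M_{ab}])^4\le\eta^4$. We show that the proportion of bad rows is $o_P(1)$. Use the identity
$$S_{(1)}\cdots S_{(l)}-\Sigma^l=\sum_{j=1}^lS_{(1)}\cdots S_{(j-1)}(S_{(j)}-\Sigma)\Sigma^{l-j}.$$
It expresses row $a$ of $M-\E[M]$ as a sum of a fixed number of vectors $v^T(S_{(j)}-\Sigma)B$. Here $B$ is deterministic with $\|B\|\le C$, while $v$ is independent of $S_{(j)}$ and $|v|\le C$ with high probability, uniformly in $a$.

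Condition on such a $v$. The vector is then the centered average of $n'=\lfloor n/k\rfloor$ independent copies of $\xi x^T$, where $\xi=v^TX$, $x=B^TX$ and $X$ is a generic observation. Split $\xi=\xi'+\xi''$, where $\xi'=\xi\,1\{|\xi|\le N^{1/8}\}$. For the part containing $\xi'$, the fourth moment bound for an average of independent variables shows that the expected sum of the fourth powers of the entries is at most
$$CpN^{1/2}/n'^2\to0 .$$
For the part containing $\xi''$, (A1) bounds the expected sum of squares by
$$\frac{\E[\xi''^2|x|^2]}{n'}\le\frac{\E[\xi''^2]\,\E|x|^2+(\E[\xi^4]\,\Var[|x|^2])^{1/2}}{n'}\le\frac{C(pN^{-1/4}+\sqrt p)}{n'}\to0 .$$
The $\ell^4$ norm is at most the $\ell^2$ norm. Hence the probability that row $a$ is bad tends to zero uniformly in $a$, and Markov's inequality proves the claim.

\emph{Step 3: the cross moments.} Work on the event $\|M\|\le C_q$, and let $K=\E_1[y_iZ_i^T]$. If row $a$ is good, then row $a$ of $M-\omega I_p$ has $\ell^4$ norm at most $2\eta$. In particular $|M_{ab}|\le1$ for all $b$, and
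$$|\varphi_a|=\prod_b|\varphi(M_{ab})|\ge e^{-C_q^2}>\kappa .$$
Thus $\mathrm{inv}_\kappa(\varphi_a)=1/\varphi_a$. By independence and $\E[Ze^{\ii uZ}]=-\ii\varphi'(u)$,
$$\E_1[Y_{ia}^\circ Z_{ib}]=-\ii\,\frac{\varphi'(M_{ab})}{\varphi(M_{ab})}-\ii M_{ab}=-\ii\,g(M_{ab}),\qquad\text{so}\qquad K_{ab}=\mathrm{Re}\,\frac{g(M_{ab})}{g(\omega)} .$$
Consequently, for a good row,
$$(K_{aa}-1)^2+\sum_{b\ne a}K_{ab}^2\le C(M_{aa}-\omega)^2+C\sum_{b\ne a}M_{ab}^4\le C_*\eta^2,$$
where $C_*$ depends only on $g$ and $\omega$, and not on $q$ or $\eta$. For a bad row, Bessel's inequality gives $\sum_bK_{ab}^2\le\E_1[y_{ia}^2]\le C$. By Step 2, $\|K-I_p\|_F^2\le C_*\eta^2+o_P(1)$. Since $\E_1[y_iX_i^T]=KA$ and $\|A\|\le\sqrt L$, it suffices to choose $\eta$ with $LC_*\eta^2<\varepsilon^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For (i) and (ii), take a sequence of matrices $\Sigma$ along which the upper limit of the supremum is attained. Pass to a subsequence on which their spectral distributions converge to some $H$. The oracle loss and $\min_{M\in\mathcal T}\|M-\Sigma\|_F^2$ are both at most $L^2$, so bounds in probability carry over to their expectations. In particular, $R(\Sor,\Sigma)\to R_{H,c}$.

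(i) Since $p/(2n)\to c$, Lemma~\ref{oracle} applies to $S_0$. For each $\varepsilon'>0$ it gives a polynomial $h$ with $\|h(S_0)-\Sigma\|_F^2\le R_{H,c}+\varepsilon'$ with high probability. For large $N$ we have $h(S_0)\in\mathcal T$, and Lemma~\ref{holdout} gives the claim.

(ii) Take $q,\kappa,\zeta$ from Lemma~\ref{latent}, and let $T=\mathrm{Re}\{\zeta\,T(q,\kappa)\}$. This matrix belongs to $\mathcal T$ for large $N$. Because $A$ commutes with $\Sigma$, we have $\tau(A[\Sigma,S_1])=0$. Lemmas~\ref{comm} and~\ref{latent}, together with~\eqref{positive} and~\eqref{replace}, give
$$\langle T,\Sigma\rangle\ge\frac{c\,\delta^2}{\sqrt L}-C_0\varepsilon-o_P(1).$$
The term $C_0\varepsilon$ is the cost of replacing $\Gamma$ by $A$ in Lemma~\ref{comm}. By the Cauchy--Schwarz inequality and (A2), $C_0$ depends only on $L$ and $c$.

Put $\gamma=c\delta^2/(2\sqrt L)$ and fix $\varepsilon=\gamma/(2C_0)$. With high probability, $\langle T,\Sigma\rangle\ge\gamma$ and $\|T\|_F\le C_1$, where $C_1$ depends only on $L,c,\delta$ and the distribution of $Z$. Since $T$ is a commutator with $S_0$, it is orthogonal to $h(S_0)$. Therefore, with high probability,
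$$\Big\|h(S_0)+\frac{\gamma}{C_1^2}\,T-\Sigma\Big\|_F^2\le\|h(S_0)-\Sigma\|_F^2-\frac{\gamma^2}{C_1^2}\le R_{H,c}+\varepsilon'-\frac{\gamma^2}{C_1^2}.$$
Apply Lemma~\ref{holdout} and let $\varepsilon'\downarrow0$. The upper limit in (ii) is at most $-\gamma^2/C_1^2$.

(iii) Fix $\Sigma_0$ in the class, and let $\Sigma=O\Sigma_0O^T$ with $O$ Haar distributed. For normal data, the posterior distribution of $\Sigma$ is invariant under conjugation by every orthogonal matrix that commutes with $S$. The posterior mean commutes with all these matrices, so it is a linear combination of the $P_\ell$. Its loss is thus at least that of $\Sor$. The posterior mean minimizes the average risk, so every estimator has average risk at least that of $\Sor$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{factor}]
Parts (i) and (iii) are unchanged. For (ii), define $g$ as in Lemma~\ref{latent}. By continuity there is a rational $u$ with $u\sigma\in(0,1/2)$ and $g(u\sigma)\ne0$. Take the constant polynomial $q=u$. Then $|\varphi_a|\ge e^{-u^2L}$, and we choose a rational $\kappa>0$ below this bound.

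Gaussian integration by parts gives $\E[Y_{ia}^\circ F_{ib}]=0$. Also, $\E[Y_{ia}^\circ Z_{ib}]=-\ii\,g(u\sigma)1\{a=b\}$. With $\zeta=\ii/\{\sigma g(u\sigma)\}$, Lemma~\ref{comm} therefore applies to $y_i=\mathrm{Re}(\zeta Y_i^\circ)$ with $\Gamma=I_p$. It gives
$$\langle T,\Sigma\rangle=2c\{\tau(\Sigma^2)-\tau^2(\Sigma)\}+o_P(1)\ge2c\delta^2+o_P(1),$$
and the proof concludes as before.
\end{proof}

\section{Proofs of Theorem~\ref{pinsker} and Corollary~\ref{cor}}
The assumptions of Theorem~\ref{pinsker} imply that $p\to\infty$. All bounds below are uniform over $\mathcal N(\delta)$, which is contained in $\mathcal C(2,0)$ once $\delta\le1/6$.

\begin{proof}[Proof of Theorem~\ref{pinsker}(i)]
For a function $\psi$, write $\alpha=\E[\psi'(Z)]$, $\beta=\E[Z\psi(Z)]$ and
$$\mathcal V(\psi)=\frac{2\E[\psi^2(Z)]+2\beta^2}{(\alpha+\beta)^2}.$$
If $J<\infty$, take smooth compactly supported functions $\psi$ tending to $\rho$ in $L^2(f)$. Then $\alpha=\E[\psi(Z)\rho(Z)]\to J$ and $\beta\to\E[Z\rho(Z)]=1$, so $\mathcal V(\psi)\to2/(1+J)$. If $J=\infty$, the definition of $J$ and the bound $\beta^2\le\E[\psi^2(Z)]$ show that $\mathcal V(\psi)$ can be made arbitrarily small.

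A compactly supported $\psi$ can be extended periodically with a long period $2\pi k$, and then approximated together with its derivative by Fej\'er sums. Hence, for any $0<\mu<(1+J)/2$, there is a trigonometric polynomial $\psi$ with rational frequencies such that $\mathcal V(\psi)<1/\mu$. Rescale it so that $\alpha+\beta=1$. For large $N$, the space $\mathcal T$ contains
$$\hat\Delta=U_\psi-D_{U_\psi}+D_{S_0}-I_p .$$

We first bound the bias of $\hat\Delta$ as an estimator of $\Sigma-I_p$. Put $B=A-I_p$, so that $\|B\|_F\le\delta$ and $\|B\|\le3\delta$. Then $X_{1a}-Z_{1a}$ is $O(\delta)$ in $L^4$. Let $K=\E[\psi(X_1)Z_1^T]$. We have $K_{aa}=\beta+O(\delta)$. For $b\ne a$, the variable $X_{1a}-B_{ab}Z_{1b}$ is independent of $Z_{1b}$, and Taylor's formula gives
$$K_{ab}=B_{ab}\,\E[\psi'(X_{1a}-B_{ab}Z_{1b})]+O(B_{ab}^2)=B_{ab}\{\alpha+O(\delta)\}.$$
Now
$$\E[\psi(X_1)X_1^T]=K(I_p+B)=D_K+(K-D_K)+D_KB+(K-D_K)B .$$
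The off-diagonal part of this matrix equals that of $(\alpha+\beta)B=B$, up to an error $O(\delta^2)$ in $\|\cdot\|_F$. Since $\Sigma-I_p=2B+B^2$ and $D_{S_0}$ is unbiased for $D_\Sigma$,
$$\|\E[\hat\Delta]-(\Sigma-I_p)\|_F=O(\delta^2).$$

For $a\ne b$, the second moment of $\psi(X_{1a})X_{1b}+X_{1a}\psi(X_{1b})$ is $\mathcal V(\psi)+O(\delta)$. The diagonal entries of $\hat\Delta$ have variance $O(1/N)$. As $2n\sim N$ and $p\to\infty$, for large $N$
$$\E\|\hat\Delta-\E[\hat\Delta]\|_F^2\le v:=\frac{p}{\mu N}.$$
With $w=\delta^2/(\delta^2+v)$, it follows that
$$\E\|I_p+w\hat\Delta-\Sigma\|_F^2\le\{(1-w)\delta+Cw\delta^2\}^2+w^2v=(1-w)\delta^2+O(w\delta^3).$$
Because $N\delta^2=O(p)$, the weight $w$ is bounded away from one and $w\delta^2$ is of order $N\delta^4/p$. Because $m=o(N\delta^2)$, the remainder in Lemma~\ref{holdout} is $o(w\delta^2)$. The maximum risk of $\hat S$ is therefore at most $\delta^2\{1-w+o(w)\}$, and
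$$N_{\mathrm{eff}}(\hat S)\ge\{1-o(1)\}\frac{pw}{(1-w)\delta^2}=\{1-o(1)\}\mu N .$$
Finally, let $\mu$ increase to $(1+J)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pinsker}(ii)]
Let $d=p(p-1)/2$. For $\theta\in\mathbb R^d$, let $\Delta_\theta$ be the symmetric matrix with zero diagonal and upper triangle $\theta$, and let $\Sigma_\theta=I_p+\Delta_\theta$. Put $r=\delta\sqrt{p/2}$, so that $\|\Delta_\theta\|_F\le\delta$ exactly when $|\theta|\le r$.

\emph{The prior.} Let $s=r/(\sqrt d+2)$, so that $s\sqrt p\sim\delta$. Let $\phi$ be the $\mathrm N_d(0,s^2I_d)$ density, and let
$$\Theta=\{\theta:\ |\theta|\le s(\sqrt d+1),\ \|\Delta_\theta\|\le5\delta/2\}.$$
Under $\phi$, the first condition has probability at least $1-e^{-1/2}$ by Gaussian concentration. The second holds with high probability, since the norm of the Gaussian Wigner matrix $\Delta_\theta$ is $\{2+o_P(1)\}s\sqrt p$. So $\Theta$ has probability at least $1/3$ for large $p$.

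Put $\chi(\theta)=\{1-\mathrm{dist}(\theta,\Theta)/s\}_+$, and let $\Pi$ be the density proportional to $\chi^2\phi$. On its support, $|\theta|\le r$ and $\|\Delta_\theta\|\le5\delta/2+\sqrt2s\le3\delta$. Thus $\Sigma_\theta\in\mathcal N(\delta)$. Since $|\nabla\chi|\le1/s$, Minkowski's inequality gives
$$I_\Pi:=4\int|\nabla\sqrt\Pi|^2\le\Big(\frac r{s^2}+\frac{2\sqrt3}s\Big)^2=\frac{d^2}{r^2}\{1+O(1/p)\}.$$

\emph{The information in one observation.} With $W=\Sigma_\theta^{-1/2}$, the density of an observation is $\det(W)\prod_af((Wx)_a)$. The assumptions make $(1+|z|)(\sqrt f)'(z)$ and $z\sqrt{f(z)}$ square integrable. Hence the square root of this density is continuously differentiable in $\theta$ as an element of $L^2$.

Let $\dot W$ be the derivative of $W$ in the coordinate $\theta_{jk}$, and let $B=\dot WW^{-1}$. The score is $\tr(B)-\rho(Z_1)^TBZ_1$. Since $\E[\rho(Z)]=0$ and $\E[Z\rho(Z)]=1$, its variance is
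$$\sum_{a\ne b}(JB_{ab}^2+B_{ab}B_{ba})+\E[\{Z\rho(Z)-1\}^2]\sum_aB_{aa}^2 .$$
The power series of $(I_p+\Delta_\theta)^{-1/2}$ shows that $B=-(e_je_k^T+e_ke_j^T)/2+B'$, where the $e_j$ are the coordinate vectors and $\tr(B'^TB')=O(\delta^2)$. The variance is therefore $(1+J)/2+O(\delta)$.

\emph{The van Trees inequality.} Let $\hat\theta$ be the upper triangle of $(\tilde S+\tilde S^T)/2$, projected onto the ball of radius $r$. Then $\|\tilde S-\Sigma_\theta\|_F^2\ge2|\hat\theta-\theta|^2/p$. Let $u$ be the square root of the joint density of $\theta$ and the sample. Integration by parts in $\theta$ gives $d=2\iint(\hat\theta-\theta)^Tu\,\nabla_\theta u$. By the Cauchy--Schwarz inequality,
$$\E|\hat\theta-\theta|^2\ge\frac{d^2}{4\iint|\nabla_\theta u|^2}=\frac{d^2}{I_\Pi+Nd\{(1+J)/2+O(\delta)\}} .$$
Hence the maximum risk $\bar R$ of $\tilde S$ satisfies
$$\frac1{\bar R}\le\frac{1+O(1/p)}{\delta^2}+\frac N{p-1}\Big\{\frac{1+J}2+O(\delta)\Big\}.$$
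It follows that $N_{\mathrm{eff}}(\tilde S)\le O(\delta^{-2})+N\{(1+J)/2+o(1)\}$, and $\delta^{-2}=o(N)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If the first limit failed, it would fail along some $\delta_k\to0$ and $N_k\to\infty$, where $N_k$ can be taken as large as we wish. This would contradict Theorem~\ref{pinsker}.

For the second limit, fix $\delta\le1/6$. By Lemma~\ref{oracle} and a subsequence argument, changing the distribution of $Z$ changes the maximum oracle risk by $o(1)$. We may therefore take $Z$ normal. The class $\mathcal N(\delta)$ is then a union of orbits on each of which the oracle risk is constant. Theorem~\ref{main}(i) and the proof of Theorem~\ref{main}(iii) show that the maximum risks of $\Sor$ and $\hat S$ differ by $o(1)$. Now apply the first limit with $J=1$.
\end{proof}

\section{Proof of Theorem~\ref{exact}}
For each coordinate $a$, let $\mathcal J_a=\{i:Z_{ia}\in\{z_-,z_+\}\}$. For $i\in\mathcal J_a$, put $\xi_i^{(a)}=(Z_{ib}/Z_{ia})_{b\ne a}\in\mathbb R^{p-1}$. Let $\mathcal E$ be the event that, for every $a$, the convex hull of $\{\xi_i^{(a)}:i\in\mathcal J_a\}$ contains the origin. This event does not involve $\Sigma$.

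The matrix $A^{-1}$ is feasible in~\eqref{program}. Let $W$ be any feasible matrix, and put $B=WA$. For $i\in\mathcal J_a$, the constraint on $(WX_i)_a=(BZ_i)_a$ implies
$$B_{aa}+\sum_{b\ne a}B_{ab}\frac{Z_{ib}}{Z_{ia}}\le1 .$$
On $\mathcal E$, a convex combination of these inequalities gives $B_{aa}\le1$. Thus the positive definite matrix $A^{1/2}WA^{1/2}$ has trace at most $p$. By the inequality between the arithmetic and geometric means, its determinant is at most one, with equality only if it equals $I_p$. So $A^{-1}$ is the unique solution.

It remains to bound the probability that $\mathcal E$ fails. If it fails at coordinate $a$, there is a unit vector $v$ with $v^T\xi_i^{(a)}>0$ for all $i\in\mathcal J_a$. Let $z_*$ be an endpoint with mass at least $\pi_0/2$. Then no $Z_i$ belongs to
$$\mathcal H_v=\Big\{z\in\mathbb R^p:\ z_a=z_*,\ \sum_{b\ne a}v_bz_b/z_*\le0\Big\}.$$
The variable $\xi=\sum_{b\ne a}v_bZ_{1b}$ has mean zero, variance one and fourth moment at most $\mu_4=\max\{3,\E[Z^4]\}$. H\"older's inequality gives $(\E|\xi|)^2\ge1/\mu_4$. By the Cauchy--Schwarz inequality, each of the events $\xi\le0$ and $\xi\ge0$ has probability at least $(\E|\xi|)^2/4$. Every $\mathcal H_v$ therefore has probability at least $\pi_1=\pi_0/(8\mu_4)$.

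These sets form a class of Vapnik--Chervonenkis dimension at most $p$. By the inequality of Vapnik and Chervonenkis (1971), the probability that one of them contains no $Z_i$ is at most $8(eN/p)^p\exp(-N\pi_1^2/128)$. For $N\ge Cp$ this is at most $8e^{-p}$. A union bound over $a$ proves the first statement.

Now let $Z$ be symmetric. Given the $a$-th coordinates, the $k=|\mathcal J_a|$ vectors $\xi_i^{(a)}$ are independent and symmetric, so their joint distribution is invariant under sign changes. Any $k$ vectors in $\mathbb R^{p-1}$ admit at most $2\sum_{j=0}^{p-2}\binom{k-1}{j}$ strict sign patterns under linear functionals (Schl\"afli's bound; see Wendel, 1962, and Cover, 1965). The conditional probability of failure at $a$ is thus at most
$$\mathrm P\{\mathrm{Bin}(k-1,1/2)\le p-2\}.$$
If $N\pi_0\ge(2+\varepsilon)p$, Chernoff's bound shows that $k\ge(2+\varepsilon/2)p$ except with probability exponentially small in $p$. For such $k$, the displayed probability is also exponentially small in $p$. A union bound over $a$ completes the proof.\hfill$\square$

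\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
Bai, Z. and Zhou, W. (2008). Large sample covariance matrices without independence structures in columns. \emph{Statistica Sinica} 18.

Bodnar, T., Derumigny, A. and Parolya, N. (2026). Higher-order nonlinear shrinkage estimation of large-dimensional covariance and precision matrices. arXiv:2612.04254.

Chen, A. and Bickel, P. J. (2006). Efficient independent component analysis. \emph{Annals of Statistics} 34.

Cover, T. M. (1965). Geometrical and statistical properties of systems of linear inequalities with applications in pattern recognition. \emph{IEEE Transactions on Electronic Computers} 14.

Dean, T. R., Wootters, M. and Goldsmith, A. J. (2019). Blind joint MIMO channel estimation and decoding. \emph{IEEE Transactions on Information Theory} 65.

Ding, X., Li, Y. and Yang, F. (2024). Eigenvector distributions and optimal shrinkage estimators for large covariance and precision matrices. arXiv:2404.14751.

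Gill, R. D. and Levit, B. Y. (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli} 1.

Huber, P. J. and Ronchetti, E. M. (2009). \emph{Robust Statistics}, 2nd edition. Wiley.

Jung, J. H., Chung, H. W. and Lee, J. O. (2021). Detection of signal in the spiked rectangular models. arXiv:2104.13517.

Lam, C. (2016). Nonparametric eigenvalue-regularized precision or covariance matrix estimator. \emph{Annals of Statistics} 44.

Lancewicki, T. and Aladjem, M. (2014). Multi-target shrinkage estimation for covariance matrices. \emph{IEEE Transactions on Signal Processing} 62.

Ledoit, O. and P\'ech\'e, S. (2011). Eigenvectors of some large sample covariance matrix ensembles. \emph{Probability Theory and Related Fields} 151.

Ledoit, O. and Wolf, M. (2004). A well-conditioned estimator for large-dimensional covariance matrices. \emph{Journal of Multivariate Analysis} 88.

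Ledoit, O. and Wolf, M. (2012). Nonlinear shrinkage estimation of large-dimensional covariance matrices. \emph{Annals of Statistics} 40.

Ledoit, O. and Wolf, M. (2020). Analytical nonlinear shrinkage of large-dimensional covariance matrices. \emph{Annals of Statistics} 48.

Lin, Z. and Pan, G. (2024). Eigenvector overlaps in large sample covariance matrices and nonlinear shrinkage estimators. arXiv:2404.18173.

Lolas, P. (2020). Regularization in high-dimensional regression and classification via random matrix theory. arXiv:2003.13723.

Perry, A., Wein, A. S., Bandeira, A. S. and Moitra, A. (2018). Optimality and sub-optimality of PCA I: spiked random matrix models. \emph{Annals of Statistics} 46.

Pinsker, M. S. (1980). Optimal filtering of square-integrable signals in Gaussian noise. \emph{Problems of Information Transmission} 16.

Silverstein, J. W. (1995). Strong convergence of the empirical distribution of eigenvalues of large dimensional random matrices. \emph{Journal of Multivariate Analysis} 55.

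Silverstein, J. W. and Choi, S.-I. (1995). Analysis of the limiting spectral distribution of large dimensional random matrices. \emph{Journal of Multivariate Analysis} 54.

Touloumis, A. (2015). Nonparametric Stein-type shrinkage covariance matrix estimators in high-dimensional settings. \emph{Computational Statistics and Data Analysis} 83. arXiv:1410.4726.

Vapnik, V. N. and Chervonenkis, A. Ya. (1971). On the uniform convergence of relative frequencies of events to their probabilities. \emph{Theory of Probability and Its Applications} 16.

Wendel, J. G. (1962). A problem in geometric probability. \emph{Mathematica Scandinavica} 11.

Yekutieli, D., Xiang, D., Wallin, J. and Bogdan, M. (2026). Hierarchical Bayesian estimation of covariance matrices. arXiv:2606.24751.

Yeredor, A. (2000). Blind source separation via the second characteristic function. \emph{Signal Processing} 80.

Yin, Y. Q., Bai, Z. D. and Krishnaiah, P. R. (1988). On the limit of the largest eigenvalue of the large dimensional sample covariance matrix. \emph{Probability Theory and Related Fields} 78.
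\endgroup

\end{document}
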